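\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\eps{\varepsilon}

\begin{document}
\title[Negatively curved metrics without isometric immersions]
{Negatively Curved $C^{2,\alpha}$ Metrics without Local Isometric Immersions and the Chaplygin Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The local isometric immersion problem in $\R^3$ is studied for two-dimensional metrics whose Gauss curvature is strictly negative and H\"older continuous. In contrast with the case of positive curvature, the problem is in general unsolvable: there are negatively curved metrics, of class $C^{2,\alpha}$ for all $\alpha<1/2$, for which no open set has a $C^2$ isometric immersion, and such metrics are generic. The Gauss-Codazzi equations are treated as a Chaplygin gas whose Riemann invariants are confined to a convex region. Thin laminates in the curvature are shown to reflect all short waves of the gas. Four of them force half a derivative of regularity on the Riemann invariants, which a further small perturbation makes impossible. Compensated compactness then gives the generic statement. The same result is obtained for the Monge-Amp\`ere equation $\det D^2u=f<0$.
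\end{abstract}

\maketitle

\section{Introduction}

Whether a two-dimensional Riemannian metric can be realized, at least locally, by a surface in $\R^3$ is one of the oldest questions of differential geometry; see the book \cite{HH}. The natural setting for classical solutions is that of $C^{2,\alpha}$ metrics, $0<\alpha<1$, and $C^2$ surfaces. In high codimension such metrics always have $C^{2,\alpha}$ isometric embeddings, by Jacobowitz \cite{J}. In $\R^3$ the same is true locally when the Gauss curvature $K$ is positive, by Alexandrov's realization theorem and the regularity theorem of Sabitov \cite{S}. When $K$ is allowed to vanish there are counterexamples. Pogorelov in \cite{Po} and Nadirashvili-Yuan in \cite{NY} constructed $C^{2,1}$ metrics with no $C^2$ immersion near a point, and the recent preprint \cite{O} gives a smooth metric with no smooth immersion near a point. In each of these examples the curvature is zero at the point in question. For $K<0$ the problem is strictly hyperbolic, and it is locally solvable for sufficiently smooth metrics \cite{HH}. Rough solutions were constructed by compensated compactness in Chen-Slemrod-Wang \cite{CSW} and Cao-Huang-Wang \cite{CHW}; see \cite{DKM,Li} for recent work on immersions of low regularity. However, the general existence theorems known to us for $K<0$ all differentiate the curvature at least once. This leaves the question of whether every $C^{2,\alpha}$ metric of negative curvature has a local $C^2$ isometric immersion into $\R^3$.

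We answer this question in the negative. There are metrics on a disc, of class $C^{2,\alpha}$ for every $\alpha<1/2$ and with curvature as close to $-1$ as we wish, for which \emph{no} open subset has a $C^2$ isometric immersion into $\R^3$. They form a residual set among the negatively curved metrics of this regularity. As far as we know, these are the first counterexamples in a class $C^{2,\alpha}$, $\alpha>0$, with nowhere vanishing curvature. The proof also shows that $\det D^2u=f$ has no local $C^2$ solution for a generic negative function $f$ in $\bigcap_{\alpha<1/2}C^\alpha$.

Our starting point is the approach of \cite{CHW}. There the Gauss-Codazzi system is written as a Chaplygin gas driven by the variation of the metric, the Riemann invariants are kept in a region which is convex in the conserved variables, and the limit is taken by the framework of \cite{CSW}. We use the same structure in the opposite direction. The Riemann invariants of a $C^2$ immersion stay locally in a small convex region, and we design the curvature so that this cannot happen. The estimate in \cite{CHW} concerns metrics $dr^2+B(r)^2d\theta^2$ with $B^2\sqrt{-K}$ monotone. In the borderline case of the helicoid this quantity is constant, and with $\theta$ as the time the gas becomes, in Lagrangian coordinates (cf.\ \cite{Pe,W}), a semilinear wave equation with constant speed. We make the speed oscillate in time. That H\"older continuous oscillations amplify waves by parametric resonance is due to Colombini-De Giorgi-Spagnolo \cite{CDS}, and Colombini-Spagnolo \cite{CS} used this to construct linear hyperbolic equations without local solutions. In our problem the characteristics depend on the unknown and are merely Lipschitz curves, so the oscillations cannot be tuned to them. We therefore let the period vary slowly, as in the chirped mirrors of optics \cite{SFSK}, and obtain a laminate which reflects all high frequencies. Four laminates are then arranged so that the reflected characteristics converge to a closed orbit. This is the geometry of the internal wave attractors of Maas-Lam \cite{ML}, and the resulting gain of regularity is an elementary analogue of the radial estimates used for such attractors in Dyatlov-Wang-Zworski \cite{DWZ}.

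The plan is the following. Section 2 describes the characteristics of bounded weak solutions and introduces the laminates. Section 3 contains the reflection estimate for one laminate. In Section 4 we combine the laminates and obtain a uniform $B^{1/2}_{2,\infty}$ bound for a Riemann invariant. The main theorem is stated and proved in Section 5.

\section{Reformulation and Laminated Metrics}

Let $g$ be a $C^2$ metric with curvature $K<0$ and Christoffel symbols $\Gamma=(\Gamma^l_{ij})$ in coordinates $y=(y_1,y_2)$. Let $X$ be a $C^{1,1}$ isometric immersion into $\R^3$ with unit normal $\mathbf n$ and second fundamental form $h=(h_{ij})$, and put $h_i=h_{ij}dy_j=-\partial_iX\cdot d\mathbf n$. Since the frame $(\partial_1X,\partial_2X,\mathbf n)$ is Lipschitz, the usual computation of $d(\partial_iX\cdot d\mathbf n)$ and $d(\partial_2X\cdot d\partial_1X)$ is valid in distributions and gives the Gauss-Codazzi system
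\begin{equation}\label{GC}
dh_i=\Gamma^l_{ij}\,dy_j\wedge h_l\quad(i=1,2),\qquad \det h=-k^2,
\end{equation}
where $k=\sqrt{-K\det g}$. By a solution we mean a bounded measurable symmetric tensor $h$ satisfying \eqref{GC} weakly. The system is invariant under smooth changes of coordinates, under $h\mapsto-h$, and under multiplication of $h$ and $k$ by the same positive constant. We recall that
\begin{equation}\label{curv}
k^2=\tfrac12\big(\partial_2^2g_{11}-2\partial_1\partial_2g_{12}+\partial_1^2g_{22}\big)+\big(\text{a smooth function of }g,\partial g\big).
\end{equation}
We shall also use that pull-back by a bi-Lipschitz map commutes with $d$ on bounded forms with bounded differential.

Two absolute constants $0<\eta\ll\sigma\ll1$ occur in the paper. The constant $\sigma$ is fixed in Section 4, and $\eta$ is then taken sufficiently small.

\begin{Definition}
A solution of \eqref{GC} is \emph{admissible} in the coordinates $y$ if
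\begin{equation}\label{cone}
|h_{11}|\le\eta h_{12},\qquad |h_{22}|\le\eta h_{12}\qquad\text{a.e.}
\end{equation}
\end{Definition}

The region \eqref{cone} is closed and convex. Up to the sign of $h$, it is preserved by homotheties, quarter turns and reflections in the axes. For an admissible solution $h_{12}=k(1+O(\eta^2))$, and the null directions of $h$ are $(1,\zeta_1)$ and $(\zeta_2,1)$, where
\[
\zeta_1=-\frac{h_{11}}{h_{12}+k},\qquad \zeta_2=-\frac{h_{22}}{h_{12}+k},\qquad|\zeta_1|,|\zeta_2|\le\eta .
\]
These slopes are the Riemann invariants.

\subsection{Characteristics of admissible solutions}
The equation for asymptotic coordinates in the next lemma is classical for smooth surfaces. We need it for weak solutions.

\begin{Lemma}\label{net}
Let $h$ be admissible in an open set $O$ in which $\Gamma$ and $k$ are smooth. Every point of $O$ has a neighborhood with a bi-Lipschitz parametrization $y=P(u,v)$ by a square, such that $P_u$ and $P_v$ are a.e.\ positive multiples of $(1,\zeta_1)$ and $(\zeta_2,1)$, and
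\begin{equation}\label{Puv}
P_{uv}=-\tilde\Gamma(P_u,P_v),\qquad
\tilde\Gamma(A,B)=\frac{dk(A)B+dk(B)A}{2k}+\Gamma^*(A,B).
\end{equation}
Here $\Gamma^*$ is bilinear, and its coefficients are fixed linear combinations of the $\Gamma^l_{ij}$.
\end{Lemma}

\begin{proof}
Let the point be the origin and put $\varrho=h_{12}+k$. The form $h_2+k\,dy_1=\varrho(dy_1-\zeta_2dy_2)$ has a locally bounded differential, so $r=\partial_2\varrho+\partial_1(\varrho\zeta_2)$ is locally bounded. Denote mollification by a superscript $\epsilon$, let $\zeta=(\varrho\zeta_2)^\epsilon/\varrho^\epsilon$, and solve
\[
\partial_2u+\zeta\,\partial_1u=0,\qquad u(y_1,0)=y_1 .
\]
As $|\zeta|\le\eta$, the solution exists on a fixed disc. Along characteristics the derivative of $\log(\partial_1u/\varrho^\epsilon)$ is $-r^\epsilon/\varrho^\epsilon$. Hence $c_1\le\partial_1u\le c_2$ with positive constants independent of $\epsilon$. Since $\zeta\to\zeta_2$ a.e., a subsequence converges to a Lipschitz function $u$ with $c_1\le\partial_1u\le c_2$ and $\partial_2u=-\zeta_2\partial_1u$. In the same way we find $v$ with $c_1\le\partial_2v\le c_2$ and $\partial_1v=-\zeta_1\partial_2v$. A displacement $e$ changes $u$ by at least $c_1(1-\eta)|e_1|$ if $|e_1|\ge|e_2|$, and changes $v$ by at least $c_1(1-\eta)|e_2|$ otherwise. Thus $(u,v)$ is bi-Lipschitz onto an open set. Let $P$ be its inverse, restricted to a square.

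Let $J$ be the rotation by $\pi/2$. Then $hP_u=kJP_u$ and $hP_v=-kJP_v$, so $(h_1,h_2)^\top$ pulls back to $kJ(P_udu-P_vdv)$. The first equation in \eqref{GC} becomes
\[
(kP_u)_v+(kP_v)_u=-2k\,\Gamma^*(P_u,P_v).
\]
Since $k\circ P$ is Lipschitz and positive, this is \eqref{Puv}.
\end{proof}

We record three consequences.

(a) By the chain rule, two such parametrizations differ locally by a change $u'=u'(u)$, $v'=v'(v)$. The curves $u=\text{const}$ therefore form a foliation of $O$. We call its leaves \emph{rays}. They are graphs over $y_2$ with Lipschitz constant at most $\eta$. Along almost every ray the vector $A=P_u$ is parallel for the smooth connection $\tilde\Gamma$, and its slope satisfies
\begin{equation}\label{Ric}
\frac{d\zeta_1}{dy_2}=-\frac{\partial_1k^2+\zeta_1\partial_2k^2}{4k^2}\,(1-\zeta_1\zeta_2)+O(|\Gamma|).
\end{equation}

(b) In the coordinates $(u,y_2)$ we have $\partial y_1/\partial u=A_1(1-\zeta_1\zeta_2)$. Hence, if $\int|\tilde\Gamma|\,ds\le1/10$ along a family of rays, the horizontal distance between two nearby rays of the family varies along them at most by a factor $2$.

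(c) Parallel transport along the rays defines the trace of $\zeta_1$ on any smooth curve whose tangents avoid the cone $|dy_1|\le\eta|dy_2|$. In a smooth family of such curves the trace is continuous in $L^2$, as one sees by approximating $A(\cdot,v_0)$ by continuous functions. This continuity characterizes the traces. The same holds for $\zeta_2$, with the axes exchanged.

\subsection{Construction of the laminates}
For $R>0$ the helicoid metric $R^2(dr^2+(1+r^2)dt^2)$ becomes, with $r=\tan x$,
\[
g_R=R^2(\sec^4x\,dx^2+\sec^2x\,dt^2).
\]
Its curvature is $-R^{-2}\cos^4x$, so that $k^2=R^2\sec^2x$. Its nonzero Christoffel symbols are
\begin{equation}\label{chr}
\Gamma^x_{xx}=2\tan x,\qquad\Gamma^t_{xt}=\Gamma^t_{tx}=\tan x,\qquad\Gamma^x_{tt}=-\sin x\cos x .
\end{equation}

Fix once and for all $\beta\in C_c^\infty((1/4,3/4))$ with $\beta\ge0$ and $\int\beta=1$. Note that $\int\beta(s)\cos2\pi s\,ds\neq0$. For $0<\tau<1/10$ set
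\[
a=\frac{1-\tau}2,\quad b=1+4\tau,\qquad \eps_n=n^{-a},\quad d_n=n^{-b},\quad t_n=\sum_{j\ge n}d_j,
\]
and for a large integer $n_0$ define
\[
\gamma(t)=\sum_{n\ge n_0}\eps_nd_n^2\,\beta\Big(\frac{t_n-t}{d_n}\Big),\qquad q(t)=1+\gamma''(t).
\]
The $n$-th term is supported in the layer $[t_{n+1},t_n]$, and the layers accumulate at $t=0$. We have $\gamma\in C^{2,a/b}$, and
\begin{equation}\label{small}
\|\gamma\|_{C^{2,\alpha}}\to0\quad\text{as }n_0\to\infty,\qquad\text{if }\alpha<a/b .
\end{equation}
Observe that $a/b\to1/2$ as $\tau\to0$. Let $\mu(t)=\eps_nd_n$ on $(t_{n+1},t_n]$ and $\mu(t)=0$ for $t\le0$. This function is nondecreasing, and $|\gamma|+|\gamma'|\le C\mu$ for $t\le t_{n_0}$.

The \emph{laminated helicoid} is the metric
\begin{equation}\label{lam}
g_R+2R^2\sec^2x\;\gamma(t)\,dx^2 .
\end{equation}
Let $h$ be a solution for this metric on a rectangle $I_1\times(-T,T)$, with $T\le t_{n_0}$ and $I_1\subset(-1,1)$. Put
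\[
\rho=R^{-1}\cos x\;h_{xx},\qquad m=-R^{-1}\cos x\;h_{xt},
\]
and suppose that
\begin{equation}\label{bounds}
0<\rho_0\le\rho\le2\rho_0,\qquad|m|\le m_0 .
\end{equation}
By \eqref{curv}, $R^{-2}k^2\cos^2x=q+O(\mu)$, and the Christoffel symbols differ from \eqref{chr} by $O(\mu)$. Thus \eqref{GC} is the Chaplygin system
\begin{equation}\label{Chap}
\rho_t+m_x=e_1,\qquad m_t+\Big(\frac{m^2-q(t)}{\rho}+e_2\Big)_x=\rho F(x)+e_3,\qquad|e_i|\le C_0\mu(t),
\end{equation}
with $F(x)=\sin x\cos x$. In front of the laminate, that is for $t<0$, the Riemann invariants
\[
w=\frac{m+1}\rho,\qquad z=\frac{m-1}\rho
\]
are the slopes $dx/dt$ of the two null directions of $h$.

\section{Reflection Estimate}

We measure regularity by seminorms which are finite for all bounded functions. For an interval $I$ and $s,\delta>0$, let
\[
\omega_I(f,s)=\inf_{\phi\in H^1(I)}\big(\|f-\phi\|_{L^2(I)}+s\|\phi'\|_{L^2(I)}\big),\qquad
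[f]_{I,\delta}=\sup_{s\ge\delta}s^{-1/2}\omega_I(f,s).
\]
A bound on $[f]_{I,\delta}$ that is uniform in $\delta$ is a bound in $B^{1/2}_{2,\infty}$. For bounded intervals and bounded functions we have the following properties.
\begin{itemize}
\item[(P1)] $[f]_{I,\delta}$ increases with $I$, and $[f]_{I,\delta}\le\delta^{-1/2}\|f\|_{L^2(I)}$.
\item[(P2)] If $|f(y)-f(y')|\le A|\bar f(y)-\bar f(y')|+B|y-y'|$ for $y,y'$ outside a null set, then $[f]_{I,\delta}\le A[\bar f]_{I,\delta}+B|I|^{1/2}+\|f\|_{L^2(I)}$.
\item[(P3)] If $\Phi$ is monotone and Lipschitz with $0<c_1\le|\Phi'|\le c_2$, then $[f\circ\Phi]_{I,\delta}\le\max(c_1^{-1/2},c_2^{1/2})[f]_{\Phi(I),\delta}$. Also $[f(c\,\cdot)]_{I,\delta}=[f]_{cI,c\delta}$ for $c>0$.
\end{itemize}
For (P2), Lipschitz extension gives $f(y)=G(y,\bar f(y))$, where $G$ has Lipschitz constants $B$ and $A$ in its two arguments. One then uses the competitor $G(y,\phi(y))$ if $s\le1$, and $0$ if $s>1$. The other properties are immediate.

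\begin{Theorem}\label{Th1}
Let $I_0\Subset I_1$ be bounded open intervals, and let $(\rho,m)$ satisfy \eqref{bounds} and \eqref{Chap} on $I_1\times(-T,T)$, with $F$ Lipschitz. There are $t_*>0$ and $C'$, depending only on $\tau,n_0,I_0,I_1,T,\rho_0,m_0,C_0,F$, such that for all $t\in(-t_*,0)$ and $\delta>0$
\[
[w(\cdot,t)]_{I_0,\delta}\le2\,[z(\cdot,t)]_{I_1,\delta}+C' .
\]
The same holds with $w$ and $z$ exchanged.
\end{Theorem}

The proof tests the system against solutions of
\begin{equation}\label{ode}
\partial_tY_1=\xi Y_2,\qquad\partial_tY_2=-\xi q(t)Y_1
\end{equation}
which decay into the laminate. In the next lemma the constants depend only on $\tau$.

\begin{Lemma}\label{decay}
Let $\theta=\tau/b$. For every sufficiently large $\lambda$ there are an integer $N\simeq\lambda^{1/b}$ and a real vector $Y^*$ with $|Y^*|\le\lambda^{-2}$ such that the solution $Y(t,\xi)$ of \eqref{ode} with $Y(t_N,\xi)=Y^*$ satisfies
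\[
|Y(0,\lambda)|=1,\qquad|Y(0,\xi)-Y(0,\lambda)|\le\tfrac14,\qquad\sup_{0\le t\le t_N}|Y(t,\xi)|\le CN^{\tau/2}
\]
for all complex $\xi$ with $|\xi-\lambda|\le\lambda^\theta$.
\end{Lemma}

\begin{proof}
We first take $\xi=\lambda$, and write $U(t,s)$ for the propagator from time $s$ to time $t$.

\smallskip\noindent\emph{Step 1: One layer.}
Let $M(\nu,\eps)\in SL_2(\R)$ be the time-one map of
\[
\frac{dY}{ds}=\nu\begin{pmatrix}0&-1\\1+\eps\beta''(s)&0\end{pmatrix}Y .
\]
Then $U(t_{n+1},t_n)=M_n:=M(\nu_n,\eps_n)$, where $\nu_n=\lambda d_n$. We only use layers with $\nu_n\le\pi$, so the propagators within a single layer are bounded. We have $M(\nu,0)=e^{\nu J}$ and $M(0,\eps)=\mathrm{Id}$. Since $\int\beta''=0$, Duhamel's formula gives
\begin{equation}\label{Mexp}
M(\pi-\kappa,\eps)=-(\mathrm{Id}+\eps\Sigma-\kappa J)+O(\eps^2+\kappa^2),
\end{equation}
where
\[
\Sigma=\frac\pi2\begin{pmatrix}0&1\\1&0\end{pmatrix}\int_0^1\beta''(s)e^{2\pi sJ}ds .
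\]
This matrix is symmetric, traceless and nonzero. Denote its eigenvalues by $\pm s_0$, $s_0>0$. The quadratic form
\[
H(\nu,\eps;Y)=\det\big(Y,M(\nu,\eps)Y\big)=\sin\nu\,|Y|^2+\eps\tilde H(\nu,\eps;Y)
\]
is invariant under $M(\nu,\eps)$, and the coefficients of $\tilde H$ are smooth.

Put $\kappa_n=\pi-\nu_n$ and let $N$ be the least integer with $\kappa_N\ge s_0\eps_N/4$. Then $N\simeq\lambda^{1/b}$. From now on
\[
\eps=\eps_N,\qquad L=\eps^2N=N^\tau .
\]
Let $N_2$ be the last $n$ with $\kappa_n\le\pi/4$. Then $N_2\le2N$, $\kappa_N=s_0\eps/4+O(1/N)$, and
\[
\kappa_{n+1}-\kappa_n\simeq1/N,\qquad\eps_n\simeq\eps,\qquad|\eps_{n+1}-\eps_n|\le C\eps/N\qquad(N\le n<N_2).
\]
For any real solution write $Y^n=Y(t_n)$ and $H_n=H(\nu_n,\eps_n;Y^n)$. The invariance of $H$ gives
\begin{equation}\label{Hn}
H_{n+1}-H_n=\big(\sin\kappa_{n+1}-\sin\kappa_n+O(\eps/N)\big)|Y^{n+1}|^2\ge\frac cN|Y^{n+1}|^2
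\end{equation}
for $N\le n<N_2$.

\smallskip\noindent\emph{Step 2: The nonresonant layers.}
Let $N_1$ be the first $n$ with $\kappa_n\ge C_1\eps$, where $C_1\ge s_0$ is a large constant. Then $N_1-N\simeq\eps N$. For $N_1\le n\le N_2$,
\[
G_n:=H_n/\sin\nu_n=\big(1+O(\eps/\kappa_n)\big)|Y^n|^2\simeq|Y^n|^2 .
\]
From this and the equality in \eqref{Hn},
\[
|G_{n+1}-G_n|\le\frac{C\eps}{N\kappa_n^2}\,G_{n+1}\qquad(N_1\le n<N_2).
\]
The factors on the right are $O(1/(\eps N))$ and their sum is bounded. For $n\ge N_2$ we use instead that $H/\sin\nu$ is smooth up to $\nu=0$ on $0\le\nu\le4\pi/5$, and equals $|Y|^2$ when the amplitude is zero. This gives $G_n\simeq|Y^n|^2$ and
\[
|G_{n+1}-G_n|\le C(\nu_n-\nu_{n+1}+\eps_n-\eps_{n+1})G_{n+1},
\]
again with small factors of bounded sum. Consequently
\begin{equation}\label{nonres}
\|U(t,s)\|\le C\qquad\text{for all }s,t\in[0,t_{N_1}].
\end{equation}

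\smallskip\noindent\emph{Step 3: The resonant layers.}
Let now $Y^N$ be a unit vector with $\Sigma Y^N=s_0Y^N$, and put $r_n=|Y^n|$. By \eqref{Mexp}, $H_N=\kappa_N+O(\eps^2)>0$, and $M_n=-\mathrm{Id}+O(\eps)$ for $N\le n\le N_1$. We claim that
\begin{equation}\label{mono}
r_l^2\le CL\,r_n^2\qquad(N\le l\le n\le N_1).
\end{equation}
Indeed, $r_j\simeq r_l$ if $|j-l|\le1/\eps$. If $n-l>1/\eps$, then \eqref{Hn} yields
\[
C\eps r_n^2\ge H_n\ge\frac cN\sum_{l<j\le l+1/\eps}r_j^2\ge\frac c{\eps N}\,r_l^2 .
\]

Next, as long as $\kappa_n\le s_0\eps/2$ we have $\eps_n=\eps(1+o(1))$, and \eqref{Mexp} gives
\[
Y^{n+1}\cdot\Sigma Y^{n+1}-Y^n\cdot\Sigma Y^n\ge(2s_0^2\eps_n-2s_0\kappa_n-C\eps^2)r_n^2\ge\tfrac12s_0\eps\;Y^n\cdot\Sigma Y^n .
\]
This applies to at least $c\eps N$ consecutive layers, so $r_l\ge e^{cL}$ for some $l\le N_1$. With \eqref{nonres} and \eqref{mono} we obtain
\begin{equation}\label{growth}
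|Y(0)|\ge cL^{-1/2}e^{cL},\qquad\sup_{0\le t\le t_N}|Y(t)|\le CL^{1/2}|Y(0)| .
\end{equation}

\smallskip\noindent\emph{Step 4: Dependence on the frequency.}
For $N\le n<N_1$, the matrix of $M_n$ in the orthonormal frames $(Y^j,JY^j)/r_j$, $j=n,n+1$, is upper triangular. Its diagonal entries are $r_{n+1}/r_n$ and $r_n/r_{n+1}$, and the remaining entry is $O(\eps)$. So $M_{n-1}\cdots M_l$ has diagonal entries $r_n/r_l$ and $r_l/r_n$, and by \eqref{mono} its off-diagonal entry is at most
\[
C\eps\sum_{l\le j<n}\frac{r_n}{r_{j+1}}\frac{r_l}{r_j}\le C\eps\cdot\eps N\cdot L\,\frac{r_n}{r_l}=CL^2\,\frac{r_n}{r_l}.
\]
Using \eqref{mono} and \eqref{nonres} once more, we get
\[
\|U(t,s)\|\le CL^2\,|Y(t)|/|Y(s)|\qquad(0\le t\le s\le t_N).
\]
Let $Y(t,\xi)$ solve \eqref{ode} with the same value at $t_N$. By Duhamel's formula and Gronwall's inequality,
\[
\frac{|Y(t,\xi)-Y(t)|}{|Y(t)|}\le\exp\big(CL^2t_N|\xi-\lambda|\big)-1 .
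\]
As $t_N\simeq N^{-4\tau}$ and $\lambda^\theta\simeq N^\tau$, the right side is $O(N^{-\tau})$. Dividing the solutions by $|Y(0)|$ and using \eqref{growth} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Constants may now depend on the quantities listed in the theorem, and $T$ may be decreased.

\smallskip\noindent\emph{Step 1: Lagrangian coordinates.}
Replace $\rho$ by $\rho-\int_0^te_1(x,t')\,dt'$. This changes $\rho$ by $O(\mu(t))$, and not at all for $t\le0$. We may thus assume that $e_1=0$, with $\rho_0/2\le\rho\le3\rho_0$. Define $p$ by $dp=\rho\,dx-m\,dt$. The map $(x,t)\mapsto(p,t)$ is bi-Lipschitz, with $x_p=1/\rho$ and $x_t=m/\rho$, and
\[
-m\,dx+\frac{m^2-q}\rho\,dt=-x_t\,dp-q\,x_p\,dt .
\]
Hence the second equation of \eqref{Chap} becomes
\begin{equation}\label{wave}
x_{tt}-q(t)x_{pp}=F(x)+x_pe_3-\partial_pe_2 .
\end{equation}
For $t<0$ the functions $w=x_t+x_p$ and $z=x_t-x_p$ satisfy
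\begin{equation}\label{transport}
w_t-w_p=z_t+z_p=F(x).
\end{equation}
In particular they are continuous in $t\le0$ with values in $L^2_{loc}$.

Choose intervals with $p(I_0,0)\Subset E_0\Subset E_1\Subset E_2\Subset E_3\Subset p(I_1,0)$, the gaps being bounded below. Let $\chi\in C_c^\infty(E_2)$ satisfy $0\le\chi\le1$ and $\chi=1$ on a fixed neighborhood of $\bar E_1$. Then $V=\chi x_t$ and $W=\chi x_p$ satisfy
\[
V_t=qW_p+f+f_1,\qquad W_t=V_p+f_2,\qquad f=\chi F(x)+\chi x_pe_3-\partial_p(\chi e_2),
\]
where $f_1,f_2$ are bounded and supported in $\operatorname{supp}\chi'$. Take the Fourier transform in $p$. For any solution of \eqref{ode},
\begin{equation}\label{dual}
\partial_t\big(Y_1\hat V+iY_2\hat W\big)=Y_1\hat f+Y_1\hat f_1+iY_2\hat f_2 .
\end{equation}
At $t=0$ the quantity in parentheses is $\frac12(Y_1+iY_2)\widehat{\chi w}+\frac12(Y_1-iY_2)\widehat{\chi z}$.

\smallskip\noindent\emph{Step 2: The reflection law at $t=0$.}
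Take functions $\psi_j\ge0$ with bounded overlap, $\sum\psi_j\le1$, and $\sum\psi_j(\xi)=1$ for large positive $\xi$. We require that $\psi_j$ be supported in $|\xi-\lambda_j|\le\lambda_j^\theta/2$, with $\lambda_j$ large, and that $|\psi_j^{(l)}|\le C_l\lambda_j^{-\theta l}$. Translates of one bump in the variable $\xi^{1-\theta}$ will do. Let $Y^{(j)}$ and $N(j)$ be given by Lemma \ref{decay} for $\lambda=\lambda_j$, and put
\[
Z^{(j)}(t,\xi)=\frac{Y^{(j)}(t,\xi)}{(Y^{(j)}_1+iY^{(j)}_2)(0,\xi)} .
\]
This function is holomorphic for $|\xi-\lambda_j|\le\lambda_j^\theta$, where the denominator has modulus at least $1/2$. For real $\xi$ the number $(Z_1^{(j)}-iZ_2^{(j)})(0,\xi)$ has modulus one. Therefore the multiplier
\[
\mathcal R(\xi)=-\sum_j\psi_j(\xi)\,(Z_1^{(j)}-iZ_2^{(j)})(0,\xi)\quad(\xi\ge0),\qquad\mathcal R(-\xi)=\overline{\mathcal R(\xi)},
\]
satisfies $|\mathcal R|\le1$. Define the real function $e$ by
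\begin{equation}\label{law}
\chi w(\cdot,0)=\mathcal R(D)\big(\chi z(\cdot,0)\big)+e .
\end{equation}
We shall show that $[e]_{E_1,\delta}\le C$.

Up to a low frequency part which is bounded in $H^1$, we have $e=2\operatorname{Re}\sum_\Lambda e_\Lambda$. Here $\Lambda$ runs over the powers of $2$, and
\[
\hat e_\Lambda=2\sum_{\Lambda\le\lambda_j<2\Lambda}\psi_j\,\big(Z_1^{(j)}\hat V+iZ_2^{(j)}\hat W\big)\big|_{t=0}.
\]
The sum has at most $C\Lambda$ terms. Integrate \eqref{dual} for the $j$-th term over $[0,t_{N(j)}]$, and write $N=\Lambda^{1/b}$. There are three contributions to $e_\Lambda$.

The boundary terms at the times $t_{N(j)}$ are $O(\Lambda\cdot\Lambda^{-2})$ in $L^2$, because $V$ and $W$ are bounded.

Since $\chi F(x)$ is Lipschitz, the $L^2$ norm of $\hat f(t,\cdot)$ on $|\xi|\simeq\Lambda$ is at most $C(\Lambda^{-1}+\Lambda\mu(t))\le CN^{-a}$ at the times involved. By Plancherel's theorem and the bounded overlap, the terms with $f$ have total $L^2$ norm at most
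\[
CN^{\tau/2}\cdot N^{-4\tau}\cdot N^{-a}=CN^{-1/2-3\tau}\le C\Lambda^{-1/2}.
\]
These two contributions have spectrum in $|\xi|\le C\Lambda$, so a derivative costs a factor $C\Lambda$.

Finally, Cauchy's estimates give $|\partial_\xi^l(\psi_jZ^{(j)})|\le C_l\Lambda^{1-\theta l}$. At a fixed distance from the origin, the convolution kernel of $\psi_jZ^{(j)}$ and its derivative are thus smaller than any power of $\Lambda$. So the terms with $f_1,f_2$ are $O(\Lambda^{-1})$ in $H^1(E_1)$.

Altogether $\|e_\Lambda\|_{L^2(E_1)}+\Lambda^{-1}\|e_\Lambda'\|_{L^2(E_1)}\le C\Lambda^{-1/2}$. Splitting the sum at $\Lambda=1/s$ gives $\omega_{E_1}(e,s)\le Cs^{1/2}$ for $s\le1$. For $s>1$ this bound is trivial.

\smallskip\noindent\emph{Step 3: Conclusion.}
The operator $\mathcal R(D)$ does not increase $\omega_\R$. Truncating competitors at $\pm\|z\|_{L^\infty}$, we also have $\omega_\R(\chi z,s)\le\omega_{E_2}(z,s)+Cs$. Hence \eqref{law} gives
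\[
[w(\cdot,0)]_{E_1,\delta}\le[z(\cdot,0)]_{E_2,\delta}+C .
\]
By \eqref{transport}, for $t<0$ the functions $w(\cdot,t)$ and $z(\cdot,t)$ differ from translates of $w(\cdot,0)$ and $z(\cdot,0)$ by uniformly Lipschitz functions. So for small negative $t$, still in the variable $p$,
\[
[w(\cdot,t)]_{E_0,\delta}\le[z(\cdot,t)]_{E_3,\delta}+C\qquad\text{for all }\delta>0,
\]
while $p(I_0,t)\subset E_0$ and $E_3\subset p(I_1,t)$. By (P3) the same inequality holds in the variable $p/\rho_0$. The map $x\mapsto p(x,t)/\rho_0$ has derivative in $[1,2]$, so returning to $x$ costs a factor $\sqrt2$ on each side. To exchange $w$ and $z$, normalize $Y^{(j)}$ by $Y_1^{(j)}-iY_2^{(j)}$ instead.
\end{proof}

\section{$B^{1/2}_{2,\infty}$ Uniform Estimate}

Let $g$ be a smooth metric of negative curvature near the origin of a coordinate plane $\bar y$, and let $\alpha<1/2$. Fix $\tau$ with $a/b>\alpha$. We modify $g$ in two stages. For small $\ell>0$ we use the coordinates $y=\bar y/\ell$, restricted to the square $\mathcal Q=(-8,8)^2$. We divide $h$ and $k$ by the value at the origin of the function $k$ of $g$. H\"older norms of metrics always refer to the fixed coordinates $\bar y$.

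Consider the point $Q_1=(1,1)$, the \emph{mirror line} $\sigma(y_1-1)+(y_2-1)=0$ through it, and the \emph{back side} $\sigma(y_1-1)+(y_2-1)>0$ of this line. Rotating by $J$, $J^2$, $J^3$ we obtain the same objects at $Q_2=(-1,1)$, $Q_3=(-1,-1)$, $Q_4=(1,-1)$. Reflecting all four in the line $y_2=-2$ we obtain four more. We describe the construction at $Q_1$. At the other seven points it is repeated in the rotated or reflected coordinates.

\emph{First}, choose $R$ with $K(Q_1)=-R^{-2}$. Identify a neighborhood of $Q_1$ with a neighborhood of $(x,t)=(0,0)$ on the helicoid by means of normal coordinates. We do this so that at $Q_1$ the vector $\partial_x$ is tangent to the mirror line and $\partial_t$ points to the back side. As the curvatures agree at $Q_1$, the difference $g_R-g$ vanishes there to third order. Using a cutoff, we replace $g$ by $g_R$ in the disc $|y-Q_1|\le1/2$ and leave it unchanged for $|y-Q_1|\ge3/4$. The change is $O(\ell^{1-\alpha})$ in $C^{2,\alpha}$ and bounded in $C^3$. Hence for small $\ell$ the new smooth metric satisfies, in the coordinates $y$,
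\begin{equation}\label{flat}
|\Gamma|+|\nabla k|+|k-1|\le\eta/2\qquad\text{on }\mathcal Q .
\end{equation}
Moreover, on the disc $|y-Q_1|\le1/2$,
\begin{equation}\label{lin}
(x,t)=\ell\,\mathsf L(y-Q_1)+O(\ell^2)\qquad\text{in }C^1,
\end{equation}
where $\mathsf L$ and $\mathsf L^{-1}$ are bounded matrices and the second row of $\mathsf L$ is a positive multiple of $(\sigma,1)$.

\emph{Second}, with $\ell$ fixed, add the term $2R^2\chi(x)\sec^2x\,\gamma(t)\,dx^2$ in this disc. The cutoff $\chi$ is chosen so that, on the curve $t=0$, it equals $1$ where $|y_1-1|\le0.3$ and $0$ where $|y_1-1|\ge0.4$. We call the set $\{x\in\operatorname{supp}\chi,\ 0\le t\le t_{n_0}\}$ the laminate at $Q_1$. For small $\ell$ and large $n_0$ it lies in $\{|y_1-1|\le0.41,\ |y_2-1|\le\sigma\}$.

Denote the resulting $C^{2,a/b}$ metric by $g_1$. By \eqref{small}, if $\ell$ is small and then $n_0$ is large, $g_1$ is as close to $g$ in $C^{2,\alpha}$ as we wish, and $|k-1|\le\eta$ on $\mathcal Q$. Outside the eight laminates, $g_1$ coincides with the smooth metric satisfying \eqref{flat}. Let $I=[1.1,1.15]$.

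\begin{Theorem}\label{Th2}
The absolute constants $\sigma$ and $\eta$ can be chosen so that, for $\ell$ small and then $n_0$ large, there is a constant $C'$ with the following property. Let $0<\delta<1/10$, and let $g_2$ be a negatively curved metric such that $g_2-g_1$ is smooth and compactly supported in the strip $\{-2<y_2<-2+\delta\}$. Then every admissible solution for $g_2$ on $\mathcal Q$ satisfies
\begin{equation}\label{unif}
[\zeta_1(\cdot,-2+\delta)]_{I,\delta}+[\zeta_1(\cdot,-2)]_{I,\delta}\le C' .
\end{equation}
\end{Theorem}

\begin{proof}
Here $C$ denotes absolute constants, independent of $\sigma$. The constants $C'$ may depend on $g_1$, but not on $g_2$, $\delta$ or the solution.

\smallskip\noindent\emph{Step 1: The gain at one laminate.}
Near $Q_1$, by \eqref{lin}, $\partial_x$ is a constant multiple of $(1,-\sigma)+O(\ell)$. The value of $h$ on $(1,-\sigma)$ is
\[
h_{11}-2\sigma h_{12}+\sigma^2h_{22}=-2\sigma+O(\eta).
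\]
Since $\eta\ll\sigma$, the solution $-h$ satisfies \eqref{bounds}, with $\rho_0$ and $m_0$ determined by $g_1$. Theorem \ref{Th1} therefore applies where $\chi=1$.

Fix a sufficiently small negative value of $t$. Let $S_1$ and $S_1'$ be the parts of this level curve over $|y_1-1|\le1/4$ and $|y_1-1|\le1/5$. They lie in front of the laminate and are $C^1$-close to the mirror line. We parametrize them by $y_1$ and write $[f]_S$ for the seminorm $[\,\cdot\,]_{\cdot,\delta}$ of the trace of $f$ on $S$. The invariants $w$ and $z$ are, in some fixed order, the two functions
\[
W_1=\frac{dx(1,\zeta_1)}{dt(1,\zeta_1)},\qquad W_2=\frac{dx(\zeta_2,1)}{dt(\zeta_2,1)} .
\]
The order is fixed because $W_1-W_2$ has a constant sign. If $\Delta$ denotes the Jacobian of $(x,t)$ with respect to $y$, then
\[
\Big|\frac{\partial W_1}{\partial\zeta_1}\Big|=\frac{|\Delta|}{dt(1,\zeta_1)^2}\ge\frac{c_*}{C\sigma^2},\qquad
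\Big|\frac{\partial W_2}{\partial\zeta_2}\Big|=\frac{|\Delta|}{dt(\zeta_2,1)^2}\le Cc_*
\]
by \eqref{lin}, with the same number $c_*>0$ in both inequalities. On $S_1$, a constant multiple of $x$ is a function of $y_1$ with derivative in $[1/2,2]$. So Theorem \ref{Th1} and (P3) give $[W_1]_{S_1'}\le C[W_2]_{S_1}+C'$. Applying (P2) to both sides, we obtain
\begin{equation}\label{gain}
[\zeta_1]_{S_1'}\le C\sigma^2[\zeta_2]_{S_1}+C' .
\end{equation}

Define $S_j$ and $S_j'$ in the same way at $Q_j$. A quarter turn exchanges $\zeta_1$ and $\zeta_2$ up to sign. Thus the rotated versions of the left side of \eqref{gain} are
\[
\mathcal N_1=[\zeta_1]_{S_1'},\qquad\mathcal N_2=[\zeta_2]_{S_2'},\qquad\mathcal N_3=[\zeta_1]_{S_3'},\qquad\mathcal N_4=[\zeta_2]_{S_4'} .
\]
In particular
\begin{equation}\label{gain4}
\mathcal N_4\le C\sigma^2[\zeta_1]_{S_4}+C' .
\end{equation}

\smallskip\noindent\emph{Step 2: Propagation to the next laminate.}
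The curve $S_4$ is parametrized by $y_2$ and is $C^1$-close to the segment $y_1=1+\sigma(y_2+1)$, $|y_2+1|\le1/4$. Its laminate lies to the right of it. Since $\eta\ll\sigma$, the coordinate $t$ of this laminate decreases along a ray which leaves $S_4$ upward. Such a ray stays in $|y_1-1|\le\sigma$ and reaches $S_1'$ from below, remaining at a fixed distance from all laminates. Let $\Phi:S_4\to S_1'$ be the map so defined. Two nearby points of $S_4$ whose heights differ by $s$ lie on rays whose horizontal distance there is between $(\sigma/2-\eta)s$ and $(2\sigma+\eta)s$. By \eqref{flat} and consequence (b) of Lemma \ref{net},
\[
C^{-1}\sigma\le|\Phi'|\le C\sigma .
\]

The parallel transport of $\tilde\Gamma$ from $\Phi(y)$ back to $y$ is a matrix $\mathrm{Id}+O(\eta)$. It is Lipschitz in $y\in S_4$, with a constant $C'$. Indeed, the transports along two nearby rays differ by end terms and by an integral of the curvature of $\tilde\Gamma$ over the strip between them, and this strip has width $O(|y-y'|)$. By consequence (a), this matrix carries the slope $\zeta_1(\Phi(y))$ to $\zeta_1(y)$ for almost every $y$. Hence
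\[
|\zeta_1(y)-\zeta_1(y')|\le2\,|\zeta_1(\Phi(y))-\zeta_1(\Phi(y'))|+C'|y-y'| ,
\]
and (P2), (P3) give
\begin{equation}\label{prop}
[\zeta_1]_{S_4}\le C\sigma^{-1/2}\mathcal N_1+C' .
\end{equation}

\smallskip\noindent\emph{Step 3: Closing the cycle.}
From \eqref{gain4}, \eqref{prop} and their rotated versions,
\[
\mathcal N_j\le C\sigma^{3/2}\mathcal N_{j+1}+C'\qquad(j\bmod4).
\]
We now fix $\sigma\le1/20$ so that $C\sigma^{3/2}\le1/2$. The $\mathcal N_j$ are finite by (P1), and therefore $\mathcal N_1\le C'$.

The rays which leave $I\times\{-2+\delta\}$ upward stay in $1.09\le y_1\le1.16$. They pass to the right of the laminate at $Q_4$ and reach $S_1'$. The argument of Step 2, now with $C^{-1}\le|\Phi'|\le C$, bounds the first term of \eqref{unif} by $C\mathcal N_1+C'$. Only the region $y_2\ge-2+\delta$, where $g_2=g_1$, has been used. The four reflected laminates bound the second term in the same way.
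\end{proof}

\section{Main Theorem and Its Proof}

Let $D\subset\R^2$ be a closed disc. We give $\bigcap_{\alpha<1/2}C^{2,\alpha}(D)$ and $\bigcap_{\alpha<1/2}C^{\alpha}(D)$ their Fr\'echet topologies, in which smooth functions are dense. Let $\mathcal G$ be the set of metrics on $D$ with coefficients in the first space and with $K<0$ everywhere. Let $\mathcal F$ be the set of negative functions in the second space. Both are open subsets of Fr\'echet spaces, so their residual subsets are dense.

\begin{Theorem}[Main Theorem]\label{Th3}
\leavevmode
\begin{itemize}
\item[(i)] For every metric $g$ in a residual subset of $\mathcal G$, no nonempty open subset of $(D,g)$ admits a $C^2$ isometric immersion into $\R^3$. More generally, none admits a $C^{1,1}$ isometric immersion whose second fundamental form is continuous at some point.
\item[(ii)] For every $f$ in a residual subset of $\mathcal F$, the equation $\det D^2u=f$ has no $C^2$ solution in any nonempty open subset of $D$.
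\end{itemize}
\end{Theorem}

\begin{proof}
Let $\iota$ range over the countably many invertible affine maps with rational coefficients which send $\overline{\mathcal Q}$ into the interior of $D$. Let $\mathcal A_\iota$ be the set of negatively curved $C^2$ metrics $g$ on $D$ such that \eqref{GC} for $\iota^*g$ has an admissible solution on $\mathcal Q$.

Suppose that $g$ has a local $C^{1,1}$ isometric immersion whose form $h$ is continuous at some interior point. At that point $\det h<0$. Choose $\iota$ with a small image near the point and with axes close to the two null directions. Then $h$ or $-h$ satisfies \eqref{cone}, so $g\in\mathcal A_\iota$. The same choice works near a point of continuity on $\partial D$. To prove (i) it is thus enough to show that each $\mathcal A_\iota\cap\mathcal G$ is nowhere dense in $\mathcal G$.

\smallskip\noindent\emph{Step 1: $\mathcal A_\iota$ is closed in the $C^2$ topology.}
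This is the compensated compactness argument of \cite{CSW}. Let $g^{(j)}\in\mathcal A_\iota$ converge in $C^2$ to a negatively curved metric $g$, and let $h^{(j)}$ be admissible solutions. By \eqref{cone} and the Gauss equation they are uniformly bounded, so a subsequence converges weak-star in $L^\infty$ to some $h$. The convex condition \eqref{cone} and the linear Codazzi equations pass to the limit. Since the differentials $dh_i^{(j)}$ are bounded in $L^\infty$, the div-curl lemma \cite{M} gives
\[
h_1^{(j)}\wedge h_2^{(j)}\rightharpoonup h_1\wedge h_2 .
\]
Hence $\det h=-k^2$ and $g\in\mathcal A_\iota$.

\smallskip\noindent\emph{Step 2: A metric outside $\mathcal A_\iota$.}
Let $g\in\mathcal G$ be smooth and let $\alpha<\alpha'<1/2$. Construct $g_1$ as in Section 4, with $\bar y$ the coordinates given by $\iota$, and keep it fixed. In the coordinates $y$, our normalization reads $k^2=-c_0K\det g$ for a constant $c_0>0$. Let $\chi\in C_c^\infty((0,2))$ equal $1$ near $I$. For small $\delta>0$ put $\eps=\delta^{\alpha'}$ and
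\[
g_2=g_1-\frac2{c_0}\,\eps\delta^2\chi(y_1)\cos\Big(\frac{y_1}\delta\Big)\beta\Big(\frac{y_2+2}\delta\Big)\,dy_2^2 .
\]
Then $\|g_2-g_1\|_{C^{2,\alpha}}\le C'\delta^{\alpha'-\alpha}\to0$. We claim that $g_2\notin\mathcal A_\iota$ if $\delta$ is small.

Otherwise there is an admissible solution for $g_2$ on $\{y\in\mathcal Q\}$. The metric $g_2$ is smooth near the strip $-2\le y_2\le-2+\delta$. In the part of the strip over $I$ we have $|\Gamma|\le C'$ and, by \eqref{curv},
\begin{equation}\label{source}
k^2=\eps\cos\Big(\frac{y_1}\delta\Big)\beta\Big(\frac{y_2+2}\delta\Big)+\tilde k,\qquad\tilde k=1+O(\eta),\quad|\nabla\tilde k|\le C' .
\end{equation}
Let $I'\subset[1.11,1.14]$ be an interval of length at least $1/50$ at whose endpoints $\cos(y_1/\delta)=0$. For $s\in I'$, the ray from $(s,-2)$ crosses the strip and arrives at a point $(\Phi(s),-2+\delta)$ with $\Phi(s)\in I$. Along it $|y_1-s|\le\eta\delta$, and the integral of $|\tilde\Gamma|$ is $O(\eps)+C'\delta$. Thus $1/2\le\Phi'\le2$. By Theorem \ref{Th2} and (P3), the function
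\[
j(s)=\zeta_1(\Phi(s),-2+\delta)-\zeta_1(s,-2)
\]
satisfies $\omega_{I'}(j,\delta)\le C'\delta^{1/2}$. For $\phi\in H^1(I')$,
\[
\int_{I'}j\sin\frac s\delta\,ds=\int_{I'}(j-\phi)\sin\frac s\delta\,ds+\delta\int_{I'}\phi'\cos\frac s\delta\,ds ,
\]
and consequently
\begin{equation}\label{upper}
\int_{I'}j(s)\sin\frac s\delta\,ds\le C'\delta^{1/2}.
\end{equation}

On the other hand, integrating \eqref{Ric} across the strip and using \eqref{source} and $\int\beta=1$, we find for almost every $s$
\[
\Big|j(s)-\frac\eps4\sin\frac s\delta\Big|\le C\eta\eps+C'\delta ,
\]
where $C$ depends only on $\beta$. For $\eta$ small, the left side of \eqref{upper} is therefore at least $\eps|I'|/16-C'\delta$. As $\eps=\delta^{\alpha'}$ with $\alpha'<1/2$, this contradicts \eqref{upper} for small $\delta$ and proves the claim.

\smallskip\noindent\emph{Step 3: Proof of (i).}
The metric $g_2$ is of class $C^{2,a/b}$ with $a/b>\alpha$, so it is a $C^{2,\alpha}$ limit of smooth metrics. By Step 1 these eventually lie outside $\mathcal A_\iota$. Thus every smooth $g\in\mathcal G$ can be approximated, in each norm $C^{2,\alpha}$ with $\alpha<1/2$, by elements of $\mathcal G\setminus\mathcal A_\iota$. Hence $\mathcal G\setminus\mathcal A_\iota$ is open and dense, and (i) follows.

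\smallskip\noindent\emph{Step 4: Proof of (ii).}
The Hessian $h=D^2u$ solves \eqref{GC} with $\Gamma=0$ and $k^2=-f$. Define $\mathcal A_\iota$ accordingly, as a set of continuous negative functions. By Step 1 it is closed under uniform convergence. In Section 4, take for $(x,t)$ affine coordinates satisfying \eqref{lin}. In the first stage replace a smooth $f$ by the constant $f(Q_1)$ near $Q_1$. In the second stage multiply this constant by $1+\chi(x)\gamma''(t)$. These changes are small in $C^\alpha$. They lead to \eqref{flat} and, with $(\rho,-m)$ a constant multiple of $(h_{xx},h_{xt})$, to \eqref{Chap} with $F=e_i=0$. The proof of Theorem \ref{Th2} uses nothing else about the coefficients. In Step 2, add $\eps\chi(y_1)\cos(y_1/\delta)\beta((y_2+2)/\delta)$ directly to $k^2$. The rest of the argument is unchanged.
\end{proof}

\begin{Remark}
The exponent $1/2$ enters twice. The laminates have finite thickness only if $b>1$, and $L=N^{1-2a}$ tends to infinity only if $a<1/2$, so their H\"older exponent $a/b$ is below $1/2$. The final contradiction also needs $\alpha'<1/2$. We do not know whether negatively curved $C^{2,\alpha}$ metrics with $1/2\le\alpha<1$ always have local $C^2$ isometric immersions. Nor does the theorem exclude $C^{1,1}$ immersions whose second fundamental form is discontinuous at every point.
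\end{Remark}

\end{document}
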